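\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\reach}{\rightsquigarrow}

\begin{document}

\title[Locally elliptic actions on $2$-dimensional $\mathrm{CAT}(0)$ complexes]{Locally elliptic actions on $2$-dimensional $\mathrm{CAT}(0)$ complexes: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that a finitely generated group acting on a $2$-dimensional $\mathrm{CAT}(0)$ complex fixes a point as soon as each of its elements does. Norin, Osajda and Przytycki proved this under any one of three additional hypotheses, none of which is needed here. The tools are Serre's lemma on trees, angle comparison, and Poincar\'e recurrence.
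\end{abstract}

\maketitle

\section{Introduction}

An action of a group is \emph{locally elliptic} if every element has a fixed point. Serre showed that a locally elliptic action of a finitely generated group on a tree has a global fixed point \cite[I.6.5]{S}. The next case to consider is the following.

\begin{center}
\textbf{Question.} \emph{Does the same hold for $\mathrm{CAT}(0)$ complexes of dimension $2$?}
\end{center}

Norin, Osajda and Przytycki \cite[Thm~1.1]{NOP} gave a positive answer provided that (i) the elements with fixed points have finite order, or (ii) the complex is locally finite, or (iii) it has rational angles. They expected these conditions to be superfluous. Their proof uses equivariant triangulations of minimal area, Helly's theorem, Masur's theorem on periodic billiard trajectories, a closing lemma of Ballmann and Brin, and a rationality theorem for graphs derived from Dehn's theorem on tilings by squares. Curved triangles and edges require a further argument, in which the metric is modified.

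Random walks have since led to results in all finite dimensions. Hou, Izeki, Ji, Karlsson and Wu treat groups of bounded exponent \cite[Thm~1.2]{HIJKW}. Schillewaert treats actions satisfying a uniform estimate $d(x,\mathrm{Fix}(g))\leq C\,d(x,gx)$ \cite{Sch}. Neither bound is assumed in (i)--(iii). Conditions (i)--(iii) were imposed in \cite{NOP} because periodic trajectories in irrational billiards were unavailable. A recent preprint of Forni \cite{F} announces such trajectories for all polygons. We will not use it, nor any other existence theorem for closed geodesics.

\medskip

Our setting is that of \cite{NOP}. A \emph{triangle complex} is a $2$-dimensional simplicial complex $X$ whose triangles and edges carry smooth Riemannian metrics, compatible under restriction. The triangles may be curved, and their sides need not be geodesic. At each vertex we allow only finitely many isometry types of triangles, and we require the quotient pseudometric $d$ to make $X$ a complete length space. Groups act by \emph{automorphisms}, that is, simplicially and preserving the Riemannian metrics.

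\begin{thm}
\label{thm:main}
If a finitely generated group $G$ acts on a $\mathrm{CAT}(0)$ triangle complex $X$ without a global fixed point, then some element of $G$ has no fixed point in $X$.
\end{thm}

This is \cite[Thm~1.1]{NOP} with conditions (i)--(iii) removed. The proof makes no distinction between rational and irrational angles, or between flat and curved triangles, and it does not use vertex links.

\medskip

\noindent\textbf{Idea of proof of Theorem~\ref{thm:main}.}
To show that $g$ has no fixed point we do not need an axis. It is enough to have a $g$-periodic path with a $g$-invariant parallel vector field that stays within $\frac{\pi}{4}$ of the velocity and crosses the edges the same way as the path. We say that such a field \emph{guides} the path. If the theorem failed, then Serre's lemma would give a cocompact family of triangles without free edges, and from it a closed surface whose loops develop into $X$. So we look for a guided loop with trivial holonomy on a closed oriented surface. Poincar\'e recurrence gives guided loops $b_1,b_2$ that carry a vector $m$ almost to $-m$, and $-m$ almost to $m$. Their commutator is then guided by $m$, and its holonomy is exactly trivial, because rotations of a circle commute.

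Several of the ideas are borrowed. Developing trajectories from a closed surface into $X$ is the strategy of \cite{NOP}. The use of recurrence in $2$-complexes goes back to Ballmann and Brin \cite{BB}. Cocompact subcomplexes without free edges come from the work of Osajda and Przytycki \cite{OP1,OP2}, and guided paths are a variant of their sheared geodesics \cite[\S8]{OP2}. Lemma~\ref{lem:transitive} adapts a classical controllability argument of Lobry \cite{L}.

\medskip

\noindent\textbf{Organisation.}
In Section~\ref{sec:guided} we define guided paths and reduce Theorem~\ref{thm:main} to three statements. These are proved, independently of one another, in Sections~\ref{sec:family}, \ref{sec:criterion} and~\ref{sec:loops}.

\section{Guided paths}
\label{sec:guided}

A \emph{triangle surface} is a closed connected oriented surface obtained from finitely many smooth Riemannian triangles by glueing sides of distinct triangles isometrically in pairs. The following notions make sense both in triangle complexes and in triangle surfaces.

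A point is \emph{regular} if it lies in the interior of a triangle. Suppose that a path passes from a triangle $T$ to a triangle $T'\neq T$ at an interior point of an edge $e$. We then identify the tangent planes of $T$ and $T'$ at that point by the isometry that is the identity along $e$ and takes the outward normal of $T$ to the inward normal of $T'$.

A \emph{segment} is a nonconstant unit speed path with regular endpoints that avoids the vertices, is a Riemannian geodesic inside the triangles, and meets the edges transversely, each time passing to a different triangle with unchanged velocity. A \emph{broken line} is a finite concatenation of segments. For a broken line $w$, we write $\overline w$ for its reverse and $P_w$ for the parallel transport along $w$.

\begin{defin}
A parallel unit vector field $u(t)$ along a broken line $w$ \emph{guides}~$w$ if
\begin{itemize}
\item on each segment of $w$, the angle between $u(t)$ and $w'(t)$ is $<\frac{\pi}{4}$, and
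\item whenever $w$ crosses an edge, $u(t)$ is transverse to that edge and points into the triangle that $w$ enters.
\end{itemize}
We then also say that the initial vector of the field guides $w$. We denote by $D(w)$ the set of all such initial vectors.
\end{defin}

The set $D(w)$ is open in the unit circle at the starting point of $w$, and
\begin{equation}
\label{eq:D}
D(w_1w_2)=D(w_1)\cap P_{w_1}^{-1}D(w_2),\qquad D(\overline w)=-P_wD(w).
\end{equation}

At the cost of an arbitrarily small error, an edge can be crossed in the direction of the parallel field.

\begin{lem}
\label{lem:detour}
Let $w$ be a segment crossing an edge $e$ at time $0$, and let $u(t)$ be a parallel unit field along $w$ with $u(0)$ transverse to $e$. Fix a sufficiently small $\delta>0$. Then for $t<0$ close to $0$ there are broken lines $w_t=\alpha_t\beta_t$ from $w(t)$ to $w(\delta)$ such that
\begin{itemize}
\item $\alpha_t$ is a segment with initial velocity $\pm u(t)$,
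\item $\beta_t$ is a segment in the interior of a triangle, and
\item $P_{w_t}u(t)\to u(\delta)$ as $t\to 0$.
\end{itemize}
If the field guides $w$, then the sign is $+$ and $u(t)$ guides $w_t$.
\end{lem}

\begin{proof}
Let $T'$ be the triangle that $w$ enters, and extend its metric smoothly a little across $e$. Take $\delta$ so small that $w(0,\delta]$ lies in the interior of $T'$ and $w[0,\delta]$ lies in a convex open ball of the extended metric. Choose the sign so that $\pm u(0)$ points into $T'$. Let $\alpha_t$ start with velocity $\pm u(t)$ and stop just after entering $T'$, so that its length tends to $0$ with $t$. Let $\beta_t$ be the geodesic in the ball from the endpoint of $\alpha_t$ to $w(\delta)$. Then $\beta_t$ converges to $w|_{[0,\delta]}$ in the $C^1$ topology. In particular, $\beta_t$ moves away from $e$ while it is near $w(0)$, and so it stays in the interior of $T'$. The other assertions follow by continuity.
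\end{proof}

Here are the three ingredients of Theorem~\ref{thm:main}.

\begin{lem}
\label{lem:family}
Suppose that a finitely generated group $G$ acts on a simply connected $2$-dimensional simplicial complex $X$, locally elliptically but without a global fixed point. Then there is a nonempty family $\mathcal T$ of triangles, consisting of finitely many $G$-orbits, such that each side of a triangle of $\mathcal T$ lies in another triangle of $\mathcal T$.
\end{lem}

\begin{prop}
\label{prop:criterion}
Let $g$ be an automorphism of a $\mathrm{CAT}(0)$ triangle complex $X$. If $P_wu=gu$ for some broken line $w$ in $X$ and some $u\in D(w)$, then $g$ has no fixed point.
\end{prop}

\begin{prop}
\label{prop:loop}
In every triangle surface there are a closed broken line $w$ and a vector $u\in D(w)$ with $P_wu=u$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the action is locally elliptic, and take $\mathcal T$ from Lemma~\ref{lem:family}. An \emph{ordered triangle} is a triangle of $\mathcal T$ with its vertices numbered $1,2,3$. Let $O$ be the finite set of $G$-orbits $[\tau]$ of ordered triangles $\tau$. An automorphism preserving an ordered triangle fixes it pointwise, so each element of $O$ determines a Riemannian triangle with numbered vertices.

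For $i=1,2,3$, partition $O$ according to the orbit of the ordered side opposite to the $i$-th vertex. Let $\rho_i$ be a permutation of $O$ whose cycles are the parts of this partition. It has the following property.
\begin{itemize}
\item[$(\star)$] For each ordered triangle $\tau$, each of the orbits $\rho_i^{\pm1}[\tau]$ has a representative that differs from $\tau$ exactly in the $i$-th vertex.
\end{itemize}
Indeed, some representative shares the other two vertices with $\tau$. It differs from $\tau$ if the part containing $[\tau]$ has at least two elements. If that part is $\{[\tau]\}$, then any other triangle of $\mathcal T$ containing these two vertices will do.

Take a black and a white triangle for each element of $O$. For all $o\in O$ and all $i$, glue the black triangle $o$ to the white triangle $\rho_i(o)$ along the sides opposite to the $i$-th vertex, respecting the numbering. Orient the black triangles by the numbering and the white ones in the opposite way. A component $S$ of the result is a triangle surface. Let $w$ and $u$ be given by Proposition~\ref{prop:loop} for $S$.

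We copy $w$ to $X$, one triangle at a time. Identify the first triangle visited by $w$ with a representative $\tau_0$ of its orbit. Whenever $w$ crosses an edge, identify the next triangle with a representative given by $(\star)$. This produces a broken line $\widetilde w$ in $X$, guided by the copy $\widetilde u$ of $u$. Since $w$ is closed, the last representative is $g\tau_0$ for some $g\in G$. Since $P_wu=u$, we have $P_{\widetilde w}\widetilde u=g\widetilde u$. By Proposition~\ref{prop:criterion}, $g$ has no fixed point, a contradiction.
\end{proof}

\section{Collapsing free edges}
\label{sec:family}

We use Serre's lemma in the following form \cite[I.6.5, Cor~2]{S}: if $s_1,\ldots,s_n$ generate a group acting on a tree without inversions, and all $s_i$ and $s_is_j$ have fixed points, then the group has a global fixed point.

\begin{proof}[Proof of Lemma~\ref{lem:family}]
If a family with the required property in the barycentric subdivision of $X$ contains one of the six pieces of a triangle, then it contains all six. Hence it comes from such a family in $X$. We may therefore subdivide, and assume that the stabiliser of each simplex fixes it pointwise.

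Let $s_1,\ldots,s_n$ generate $G$. Choose a vertex $x$ and edge-paths $p_i$ from $x$ to $s_ix$. For each word $h$ of the form $s_i$ or $s_is_j$, let $p_h$ be the path $p_i$ or $p_i\cdot s_i(p_j)$, respectively. Let $r_h$ be an edge-path from $x$ to a vertex fixed by $h$. The finitely many closed paths $p_h\cdot h(r_h)\cdot\overline{r_h}$ are contractible in some finite connected subcomplex $K$. The complex $Y=GK$ is connected and has finitely many orbits of simplices.

Let $\widetilde Y$ be the universal cover of $Y$, with a basepoint $\widetilde x$ over $x$. Lift $s_i$ to the automorphism $\widetilde s_i$ of $\widetilde Y$ sending $\widetilde x$ to the endpoint of the lift of $p_i$ starting at $\widetilde x$. By the choice of $K$, each of $\widetilde s_i$ and $\widetilde s_i\widetilde s_j$ fixes the endpoint of the lift of the corresponding~$r_h$.

Suppose that an edge $e$ lies in exactly one triangle $T$ of $Y$. If $ge\subset T$, then $gT=T$, and so $ge=e$. Hence we can collapse all the triangles $gT$ from their sides $ge$ simultaneously and equivariantly. After finitely many such steps, we have an equivariant deformation retraction of $Y$ onto a subcomplex $Y'$ in which no edge lies in exactly one triangle. Let $\mathcal T$ be the family of triangles of $Y'$.

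If $\mathcal T$ is empty, then the preimage of $Y'$ in $\widetilde Y$ is a tree. The deformation retraction lifts to one of $\widetilde Y$ onto this tree, commuting with all $\widetilde s_i$. Thus all $\widetilde s_i$ and $\widetilde s_i\widetilde s_j$ have fixed points in the tree. By Serre's lemma, the $\widetilde s_i$ have a common fixed point. Its image in $Y$ is fixed by $G$, a contradiction.
\end{proof}

\section{Excluding a fixed point}
\label{sec:criterion}

We use the following basic properties of $\mathrm{CAT}(0)$ spaces \cite[II.1.4 and~II.1.7]{BH}. Local geodesics are geodesics, geodesics depend continuously on their endpoints, and the angles of a triangle do not exceed those of its Euclidean comparison triangle.

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Suppose that $g$ has a fixed point. Then $g^6$ fixes a vertex $q$. Replacing $g$ by $g^6$ and $w$ by $w\cdot gw\cdots g^5w$, we may assume that $gq=q$.

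For a regular point $y$, let $n(y)$ be the terminal velocity of the geodesic from $q$ to $y$. Near $y$ the metric $d$ is Riemannian, so $n$ is a continuous unit vector field. For a unit vector $v$ at $y$, let $\varphi(v)\in[0,\pi]$ be the angle between $v$ and $n(y)$. Let $\varphi^*(v)$ be the point of $[\frac{\pi}{4},\frac{3\pi}{4}]$ closest to $\varphi(v)$.

\smallskip
\noindent\textbf{Step 1.} \emph{Each segment $\sigma$ is a geodesic of $X$.}
\smallskip

The parts of $\sigma$ between its edge crossings are local geodesics, hence geodesics. Suppose that $\sigma(0)$ lies in an edge $e$. In each triangle containing $e$, take Fermi coordinates along $e$. They identify a neighbourhood of $\sigma(0)$ with a neighbourhood of the origin in a union of Euclidean half-planes glued along their boundary. There are finitely many isometry types of these triangles, so this identification is $(1+o(1))$-bilipschitz on the ball of radius $t$, as $t\to0$. The points $\sigma(\pm t)$ correspond, up to $o(t)$, to opposite points of norm $t$ in the plane formed by two of the half-planes. Hence $d(\sigma(-t),\sigma(t))=2t-o(t)$. So the two parts of $\sigma$ meet at angle $\pi$, and together they form a geodesic.

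\smallskip
\noindent\textbf{Step 2.} \emph{If a segment has initial velocity $v_0$ and terminal velocity $v_1$, then $\varphi(v_1)\leq\varphi(v_0)$. Equality is possible only if both are $0$ or both are $\pi$.}
\smallskip

The geodesic triangle spanned by the segment and $q$ has angles $\pi-\varphi(v_0)$ and $\varphi(v_1)$ at the endpoints of the segment. By comparison, their sum is at most $\pi$. If it is $\pi$, then they are equal to the comparison angles, and the comparison triangle is degenerate.

\smallskip
\noindent\textbf{Step 3.} \emph{If a field $u(t)$ guides a segment $\sigma$, then $\varphi^*(u(t))$ is nonincreasing on the set of $t$ with $\sigma(t)$ regular. If it is constant, then its value is $\frac{\pi}{4}$ or $\frac{3\pi}{4}$.}
\smallskip

Inside a triangle, the oriented angle between $u(t)$ and $\sigma'(t)$ is constant, of absolute value $<\frac{\pi}{4}$. Thus near any time at which $\varphi(u(t))\in(\frac{\pi}{4},\frac{3\pi}{4})$, the function $\varphi(\sigma'(t))$ takes values in $(0,\pi)$ and differs from $\varphi(u(t))$ by a constant. By Step~2, both functions are strictly decreasing there. This proves the second assertion, and also the first one for segments in the interior of a triangle.

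Now let $\sigma$ cross an edge at time $0$, and take $w_t=\alpha_t\beta_t$ from Lemma~\ref{lem:detour}. Transporting $u(t)$ along $\alpha_t$ does not increase $\varphi^*$, by Step~2. Neither does transporting it further along $\beta_t$, by the previous paragraph. Hence for $s<t<0$ close to $0$ we have
\[
\varphi^*(P_{w_t}u(t))\leq\varphi^*(u(t))\leq\varphi^*(u(s)).
\]
Letting $t\to0$ gives $\varphi^*(u(\delta))\leq\varphi^*(u(s))$ for all small $\delta>0$, which completes Step~3.

\smallskip

Since $g$ fixes $q$, we have $\varphi^*(P_wu)=\varphi^*(gu)=\varphi^*(u)$. By Step~3, the field guiding $w$ satisfies either $\varphi\leq\frac{\pi}{4}$ throughout, or $\varphi\geq\frac{3\pi}{4}$ throughout. In the first case $\varphi(w')<\frac{\pi}{2}$. Then for each segment of $w$ the triangle in Step~2 has an obtuse angle at the starting point, so the segment ends farther from $q$ than it starts. In the second case $\varphi(w')>\frac{\pi}{2}$, the obtuse angle is at the other endpoint, and each segment ends closer to $q$ than it starts. Both are impossible, since $g$ takes one endpoint of $w$ to the other and fixes $q$.
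\end{proof}

\section{Guided loops with trivial holonomy}
\label{sec:loops}

It remains to prove Proposition~\ref{prop:loop}. Let $S$ be a triangle surface, and let $\Omega$ be the space of unit vectors at its regular points. Moving along segments defines the geodesic flow $\Phi_t$. We need two standard facts, which are the same as for billiards (see \cite[Chap~6]{CFS} and \cite[\S3]{BB}).
\begin{itemize}
\item Almost every trajectory is defined for all time. The flow preserves the Liouville measure on $\Omega$, which is finite and positive on nonempty open sets.
\item Let $E$ be the union of the edges of $S$ and a geodesic arc in the interior of a triangle. The first return map of the flow to the set of unit vectors based on $E$ and transverse to $E$ is defined and invertible almost everywhere. It preserves the finite measure $\mu=|\sin\psi|\,d\psi\,ds$, where $s$ is the arc length on $E$ and $\psi$ is the angle with $E$.
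\end{itemize}
In particular, the Poincar\'e recurrence theorem applies to both systems.

Fix a regular point $x$, and identify the circle $C$ of unit vectors at $x$ with $\R/2\pi\Z$, so that the vector opposite to $u$ is $u+\pi$. A \emph{loop} is a broken line from $x$ to $x$; recall that broken lines are nonconstant. Since $S$ is oriented, the transport along a loop $w$ is a rotation $u\mapsto u+\theta(w)$ of $C$.

\begin{lem}
\label{lem:cover}
Each $u\in C$ guides some loop.
\end{lem}

\begin{proof}
Let $\sigma\colon[-r,r]\to S$ be a geodesic with $\sigma'(0)=u$, contained in a convex open ball of regular points. Let $J$ be a short geodesic arc in that ball, orthogonal to $\sigma$ at $\sigma(r)$. For $y\in J$, let $u_y$ be the transport of $u$ along the geodesic $xy$. For $c>0$, let $V$ be the set of unit vectors at points $y\in J$ making an angle $<c$ with $u_y$. Let $N$ be the set of unit vectors based on edges and making an angle $\leq c$ with the edge.

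As $c\to0$, the measure $\mu(V)$ is of order $c$, whereas $\mu(N)=O(c^2)$. Take $c$ so small that $\mu(V)>\mu(N)$. The first return map to $V\cup N$ preserves $\mu$, so it cannot send almost all of $V$ into $N$. Hence there is a segment $\eta$, with initial and terminal velocities in $V$, that crosses edges only at angles $>c$. Let $y\in J$ be its starting point.

If $J$ and $c$ are small enough, then any geodesic of length $2r$ with terminal velocity in $V$ is $C^1$-close to $\sigma$, and meets $J$ only at its end. Thus $\eta$ is longer than $2r$, and at time $2r$ before its end it passes through a point $z$ close to $\sigma(-r)$, with velocity close to $\sigma'(-r)$. Consider the loop formed by the geodesic $xy$, the part of $\eta$ from $y$ to $z$, and the geodesic $zx$. Along the middle part, the transport of $u$ makes a constant angle $<c$ with the velocity, and so it crosses each edge the same way as $\eta$. The other two parts are $C^1$-close to the halves of $\sigma$, and along them the transport of $u$ is close to $\sigma'$. Hence $u$ guides this loop.
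\end{proof}

\begin{lem}
\label{lem:transitive}
Suppose that the angles $\theta(w)$ of loops $w$ are dense in $\R/2\pi\Z$. Then for any nonempty open $A,B\subset C$ there are a loop $w$ and $u\in A\cap D(w)$ with $P_wu\in B$.
\end{lem}

\begin{proof}
Let $U(A)\subset\Omega$ be the set of all $P_wu$, where $w$ is a broken line starting at $x$ and $u\in A\cap D(w)$. It is nonempty. It is also open, since we can vary both $u$ and the endpoint of $w$. It suffices to show that $U(A)$ is dense. Indeed, then some vector of $U(A)$ is opposite to a vector of $U(B+\pi)$. If $w_1,w_2$ are the corresponding broken lines, then by \eqref{eq:D} the loop $w_1\overline{w_2}$ is as required.

Let $F$ be the closure of $U(A)$ in $\Omega$, and note that $A\subset F$. Let $v\in F$, and let $\sigma$ be a segment of length $t$ starting at the base point of $v$. We claim that $P_\sigma v\in F$ in each of the following cases:
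\begin{enumerate}[(a)]
\item $\sigma$ has initial velocity $v$,
\item $\sigma$ has initial velocity $-v$,
\item $\sigma$ lies in the interior of a triangle.
\end{enumerate}

In case (a), the map $\Phi_t$ is defined and continuous near $v$, and it sends vectors of $U(A)$ to vectors of $U(A)$.

In case (b), $\Phi_t$ maps a neighbourhood of $P_\sigma v$ homeomorphically onto a neighbourhood of $v$. Thus every neighbourhood of $P_\sigma v$ contains a nonempty open set $W$ with $\Phi_tW\subset U(A)$. By Poincar\'e recurrence, there are $v_1\in W$ and $s>t$ with $\Phi_sv_1\in W$. The vector $\Phi_sv_1=\Phi_{s-t}\Phi_tv_1$ lies in $U(A)$. Hence $P_\sigma v\in F$.

For case (c), let $H_\alpha$ be the smooth vector field on $\Omega$ whose local flow transports each vector along the geodesic making the oriented angle $\alpha$ with it. We have $H_\alpha=\cos\alpha\,H_0+\sin\alpha\,H_{\pi/2}$. The forward flows of $H_{\pi/8}$ and $H_{-\pi/8}$ preserve $U(A)$, and hence $F$. By (b), the forward flow of $H_\pi$ also preserves $F$. Every $H_\alpha$ is a linear combination of these three fields with nonnegative coefficients. By the Lie--Trotter product formula, its forward flow is therefore a limit of compositions of their forward flows. So it preserves the closed set $F$, which proves the claim.

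Now let $w$ be any broken line starting at $x$, and let $u\in A$. By the claim and Lemma~\ref{lem:detour}, we have $P_wu\in F$ provided that the transport of $u$ is transverse to the edge at each crossing of $w$. This excludes only finitely many $u$, and so $P_wA\subset F$. Every regular point $y$ is the endpoint of some such $w$, and we can precede $w$ by any loop. By the density assumption, the resulting sets $P_wA$ cover the unit circle at $y$. Thus $F=\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loop}]
Suppose that no loop $w$ with $D(w)\neq\emptyset$ has $\theta(w)=0$. For $u,v\in C$, write $u\reach v$ if there are $\eps>0$ and loops $w_1,w_2,\ldots$ with
\[
(u-\eps,u+\eps)\subset D(w_k)\ \text{ for all }k,\qquad u+\theta(w_k)\to v.
\]
Clearly $u\reach u+\theta(w)$ for $u\in D(w)$. Concatenating or reversing the loops and halving $\eps$, we see from \eqref{eq:D} that $\reach$ is transitive, and that
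\begin{equation}
\label{eq:reverse}
u\reach v\quad\text{implies}\quad v+\pi\reach u+\pi.
\end{equation}

\smallskip
\noindent\textbf{Step 1.} \emph{After possibly reversing the orientation of $C$, there is an arc $I=(m-\delta,m+\delta)$ such that $u\reach v$ for all $u<v$ in $I$. Moreover, the angles $\theta(w)$ are dense.}
\smallskip

By Lemma~\ref{lem:cover}, the open sets $D(w)$ cover $C$. So there is $\delta\in(0,\frac{\pi}{2})$ such that every arc $(u-2\delta,u+2\delta)$ lies in one of them. Starting from any $u_0\in C$, choose inductively loops $w_i$ with $(u_i-2\delta,u_i+2\delta)\subset D(w_i)$, and put $u_{i+1}=u_i+\theta(w_i)$. As the $P_{w_i}$ are rotations, for $i<j$ the entire arc $(u_i-2\delta,u_i+2\delta)$ lies in $D(w_i\cdots w_{j-1})$.

By our assumption, the $u_i$ are distinct. Hence a subsequence converges strictly monotonically to some $m$, and we may assume that it is increasing. The loops $w_i\cdots w_{j-1}$ between its consecutive terms, from some point on, form a sequence $a_k$ with $I\subset D(a_k)$ and $0<\theta(a_k)\to0$. Their powers have a dense set of angles. For $u<v$ in $I$, the powers of $a_k$ with exponents $\lfloor (v-u)/\theta(a_k)\rfloor$, for large $k$, show that $u\reach v$. Here we can use any $\eps$ with $[u-\eps,v+\eps]\subset I$.

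\smallskip
\noindent\textbf{Step 2.} \emph{We have $m\reach m+\pi$ and $m+\pi\reach m$.}
\smallskip

By Lemma~\ref{lem:transitive}, there are $u,v\in(m,m+\delta)$ with $u\reach v+\pi$. Likewise, there are $u',v'\in(m-\delta,m)$ with $u'+\pi\reach v'$. By Step~1 and \eqref{eq:reverse},
\[
m\reach u\reach v+\pi\reach m+\pi\reach u'+\pi\reach v'\reach m.
\]

\smallskip
\noindent\textbf{Step 3.} \emph{The vector $m$ guides a commutator.}
\smallskip

By Step~2, there are $\eps>0$ and loops $b_1,b_2$ with $\theta(b_i)=\pi+\eps_i$ and $|\eps_i|<\eps$, such that $D(b_1)$ and $D(b_2)$ contain the $\eps$-neighbourhoods of $m$ and $m+\pi$, respectively. By \eqref{eq:D}, the sets $D(\overline{b_1})$ and $D(\overline{b_2})$ contain the $\eps$-neighbourhoods of $m+\eps_1$ and $m+\pi+\eps_2$, respectively. Along $w=b_1b_2\overline{b_1}\,\overline{b_2}$, the vector $m$ is transported as follows:
\[
m\ \xrightarrow{\ b_1\ }\ m+\pi+\eps_1\ \xrightarrow{\ b_2\ }\ m+\eps_1+\eps_2\ \xrightarrow{\ \overline{b_1}\ }\ m+\pi+\eps_2\ \xrightarrow{\ \overline{b_2}\ }\ m.
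\]
Each of the first four vectors guides the loop that follows it. Thus $m\in D(w)$ and $\theta(w)=0$, contrary to our assumption.
\end{proof}

\end{document}
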